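\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{subsection}

\def\kk{\Bbbk}
\def\PP{\mathbb{P}}
\def\Oc{\mathcal{O}}
\def\Kc{\mathcal{K}}
\def\Jc{\mathcal{J}}
\def\Rc{\mathcal{R}}
\def\ren{\mathfrak{r}}
\def\hen{\mathfrak{h}}
\def\men{\mathfrak{m}}
\def\dd{\mathsf{d}}
\def\wA{\widetilde A}
\def\wP{\widetilde P}
\def\Ocl{\Omega^{\operatorname{cl}}}
\def\ch{\operatorname{ch}}
\def\ev{\operatorname{ev}}
\def\Exp{\operatorname{Exp}}
\def\FL{\operatorname{FL}}
\def\Ker{\operatorname{Ker}}
\def\SJ{\operatorname{SJ}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pf{\noindent{\sl Proof:} }

\title{Lower central series, Jordan elements\\ and noncommutative forms}
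\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\addtocounter{section}{-1}

\section{Introduction.}

This paper has three aims.

\vskip .3cm

\noindent {\bf (0.1)} Let $V$ be a finite-dimensional vector space over a field $\kk$ of characteristic $0$. Several theorems express commutators in the free algebras on $V$ through differential forms. According to Reutenauer \cite{Re}, the abelianized commutant of the free Lie algebra is dual to closed 2-forms. Kapranov \cite{K2} extended this to forms of all degrees by means of a free dg-Lie algebra, and compared the result with a theorem of Feigin and Shoikhet \cite{FS} on the free associative algebra $A=T(V)$. Put
\[
L_1=A,\qquad L_{m+1}=[A,L_m],\qquad M_m=A\,L_m .
\]
Their theorem identifies $A/M_3$ with the even forms and $L_2/L_3$ with the closed even forms of positive degree.

These results concern the first layers only. The deeper layers are modules of finite length over polynomial vector fields. There are bounds on their constituents, and computations for small $m$ or small $\dim V$, see \cite{DKM,DE,EKM,AJ,BJ,Ke,JO}. But the ideal $M_m$, which consists of the identities of Lie nilpotent algebras of class $m-1$, has been determined for all $V$, as far as I know, only for $m\leq 5$ \cite{Vo,EKM,SV}.

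Our first aim is to determine it for every $m$. One has to replace differential forms by noncommutative ones. Let $\wA$ be the free superalgebra on even letters $x\in V$ and odd letters $dx$. For a word $a\in A$, let $\Phi_j(a)\in\wA$ be the sum of all words obtained by replacing $2j$ letters $x$ of $a$ by $dx$. Both $A$ and $\wA$ carry Kapranov's commutator filtration $F^\bullet$ \cite{K1}, for which the Poincar\'e--Birkhoff--Witt theorem provides explicit bases. We prove (Theorem \ref{thm:lcs}) that
\[
a\in M_m\quad\Longleftrightarrow\quad a\in F^{m-1}A\ \text{ and }\ \Phi_j(a)\in F^{\lfloor (m-1)/2\rfloor}\wA\ \text{ for all } j .
\]
The spaces $L_m$ are then recovered from the $M_m$ (Proposition \ref{prop:L}).

\vskip .3cm

\noindent {\bf (0.2)} The second aim is a criterion for Jordan elements. An element of $A$ is called Jordan if it can be obtained from $1$ and $V$ by linear combinations and the operation $ab+ba$. Such elements form the free special Jordan algebra $\SJ(V)$, and they are fixed by the reversal of words $a\mapsto a^*$. Cohn \cite{Co} proved in 1954 that the converse holds for three generators and fails for four. It has been an open problem since then to recognize Jordan elements, as the criteria of Friedrichs and Dynkin--Specht--Wever recognize Lie elements; see \cite{Ro} for one approach. We prove (Theorem \ref{thm:jordan}) that
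\[
a\in\SJ(V)\quad\Longleftrightarrow\quad a^*=a\ \text{ and }\ \Phi_j(a)\in F^{j}\wA\ \text{ for all } j .
\]

\vskip .3cm

\noindent {\bf (0.3)} The third aim is to count. We obtain closed formulas for the $GL(V)$-characters of all the algebras $A/M_m$, of $\SJ(V)$, and of $L_m/L_{m+1}$ for odd $m$ (Chapter \ref{sec:char}). For even $m$ we find only the dimensions of the multilinear parts of $L_m/L_{m+1}$. As an example, the multilinear parts of $\SJ$ in degrees $1,\dots,10$ have dimensions
\[
1,\ 1,\ 3,\ 11,\ 55,\ 330,\ 2345,\ 19047,\ 174015,\ 1761695 .
\]
The first seven numbers agree with Glennie's computation \cite{Gl}. The eighth is smaller by $42$ than the dimension $19089$ found for the free Jordan algebra in \cite{DH}, and $42$ is the dimension of the representation $(3,3,2)$ of $S_8$ which carries Glennie's identity. We prove nothing about the free (non-special) Jordan algebra itself.

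\vskip .3cm

\noindent {\bf (0.4)} The map $\Phi$ is a homomorphism for the Fedosov product of Cuntz and Quillen \cite{CQ}; its reduction modulo $F^1$ is the map used in \cite{FS}. The necessity of both criteria is easy, and in the Jordan case it is close to Shestakov's realization \cite{Sh} of Kantor doubles as quotients of special Jordan superalgebras. The form of the criterion in (0.1) was suggested by the primary decomposition of the powers of an ideal of $2\times2$ minors \cite{DEP}.

The substance of the paper is the sufficiency. Both criteria reduce to one statement on the free Poisson algebra. Its proof rests on the observation that the odd part of any Lie superalgebra generates a quadratic commutative algebra which, in degrees $\geq 4$, carries a Poisson bracket. In our case this algebra turns out to be, in those degrees, the Poisson envelope of the algebra of closed forms. We control that envelope by the regularity argument of Gruson, Lazarsfeld and Peskine \cite{GLP}. From the existing theory of the lower central series we use only the inclusions \eqref{eq:GL} and \eqref{eq:BJ}.

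\vskip .3cm

\noindent {\bf (0.5)} Chapter 1 states the criteria and reduces them to Theorem \ref{thm:sigma}. That theorem is proved in Chapters 2 and 3. Chapter 4 contains the character formulas.

\section{Commutators and noncommutative forms.}

\subsection{The commutator filtration.}\label{subsec:conv}

Our constructions are polynomial functors, so they extend to superspaces by the Koszul sign rule. A statement about such functors can be checked on multilinear components. Equivalently, it can be checked on purely even, or on purely odd, spaces of all dimensions. We write formulas for even arguments, and a formula with a repeated argument stands for its polarization. The change of parity is denoted by $\Pi$. The space $V$ is even unless we say otherwise.

For a superspace $U$, let $F^wT(U)$ be spanned by the products $l_1\cdots l_p$ of Lie monomials in elements of $U$ such that $\sum(\operatorname{length}(l_i)-1)\geq w$. Then $F^iF^j\subset F^{i+j}$ and $[F^i,F^j]\subset F^{i+j+1}$. The associated graded algebra is the free Poisson superalgebra $S(\FL(U))$, graded by the {\em weight}, i.e., by the number of brackets \cite{K1}. The {\em symbol} of $a\in F^w$ is its class in $F^w/F^{w+1}$. We put
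\[
A=T(V),\quad \wA=T(V\oplus dV),\quad P=\operatorname{gr}A,\quad \wP=\operatorname{gr}\wA ,
\]
where $dV=\Pi V$. The weight $0$ parts are $P_0=\Oc=S(V)$ and $\wP_0=\Omega$, the algebra of polynomial forms. The odd derivation $d$ of $\wA$ with $x\mapsto dx\mapsto 0$ preserves $F$ and acts on $\wP$.

Each $M_m$ is a two-sided ideal contained in $F^{m-1}A$. By Latyshev and Gupta--Levin \cite{GL},
\be\label{eq:GL}
M_iM_j\subset M_{i+j-2},\qquad i,j\geq2 .
\ee
By Bapat and Jordan \cite{BJ},
\be\label{eq:BJ}
M_iM_j+M_jM_i\subset M_{i+j-1},\qquad [M_i,L_j]\subset L_{i+j},\qquad i\text{ odd}.
\ee
Since $[u,fl]=[uf,l]+[lu,f]$, it follows that
\be\label{eq:MM}
[M_i,M_j]\subset L_{i+j},\qquad i,j\text{ odd}.
\ee

\subsection{The two criteria.}

Let $\Phi_j:A\to\wA$ be the linear maps defined in (0.1).

\begin{thm}\label{thm:lcs}
Let $m\geq1$ and $k=\lfloor (m-1)/2\rfloor$. An element $a\in A$ lies in $M_m$ if and only if $a\in F^{m-1}A$ and $\Phi_j(a)\in F^k\wA$ for all $j$.
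\end{thm}

\begin{thm}\label{thm:jordan}
An element $a\in A$ is a Jordan element if and only if $a^*=a$ and $\Phi_j(a)\in F^j\wA$ for all $j$.
\end{thm}

\begin{ex}
For $a=xy+yx$ the element $\Phi_1(a)=dx\,dy+dy\,dx$ is a supercommutator, so it lies in $F^1$. For Cohn's tetrad $a=x_1x_2x_3x_4+x_4x_3x_2x_1$ we have $\Phi_2(a)\equiv 2\,dx_1dx_2dx_3dx_4\not\equiv0$ modulo $F^1$, so $a$ is not Jordan.
\end{ex}

Equip the even part of $\wA[t]$ with the associative product
\[
\alpha\circ\beta=\alpha\beta+\tfrac t2\,d\alpha\,d\beta ,
\]
and let $\Phi$ be the homomorphism from $A$ to this algebra which is the identity on $V$. Then $\Phi(ax)=\Phi(a)x+\frac t2 d\Phi(a)\,dx$ and $d\Phi(ax)=d\Phi(a)\,x+\Phi(a)\,dx$. By induction on the length of a word, $\Phi=\sum_j(t/2)^j\Phi_j$.

\vskip .2cm

\noindent {\sl Proof of necessity in Theorems \ref{thm:lcs} and \ref{thm:jordan}:} The $\circ$-commutator of $\alpha$ and $\beta$ is
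\[
\gamma=[\alpha,\beta]+\tfrac t2(d\alpha\,d\beta-d\beta\,d\alpha),\qquad\text{and}\qquad d\gamma=d[\alpha,\beta].
\]
If $\beta\in F^k\wA[t]$, then $\gamma\in F^k\wA[t]$ and $d\gamma\in F^{k+1}\wA[t]$. If moreover $d\beta\in F^{k+1}\wA[t]$, then $\gamma\in F^{k+1}\wA[t]$. So $\Phi(L_{2k+1})\subset F^k\wA[t]$ by induction. As $F^k\wA[t]$ is stable under $\circ$-multiplication, it contains $\Phi(M_{2k+1})$, and hence $\Phi(M_{2k+2})$.

Next, $\alpha\circ\beta+\beta\circ\alpha=\alpha\beta+\beta\alpha+\frac t2[d\alpha,d\beta]$, where the last bracket is a supercommutator. So the even part of $\sum_jt^jF^j\wA$ is closed under this operation. It contains $1$ and $V$, hence $\Phi(\SJ(V))$. \qed

\subsection{Passage to the free Poisson algebra.}

Filter $\wA[t]$ by the spaces $\sum_jt^jF^{w-j}\wA$. The associated graded algebra for the product $\circ$ is the even part of $\wP[t]$, with its usual product and with the Poisson bracket
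\be\label{eq:bracket-t}
\{\alpha,\beta\}_t=\{\alpha,\beta\}+t\,d\alpha\,d\beta .
\ee
So $\Phi$ preserves the filtrations and induces a Poisson homomorphism
\[
\varphi=\sum_jt^j\varphi_j:\ P\longrightarrow(\wP[t],\{-,-\}_t).
\]
If $a\in F^wA$ has symbol $u$, then $\Phi_j(a)\in F^{w-j}\wA$ has symbol $2^j\varphi_j(u)$.

Let $J\subset P$ be the smallest subspace which contains $1$ and $V$ and is closed under $ab$ and $\{\{a,b\},c\}$. It is graded by weight and has only even weights. For $s\geq0$ put
\[
E_s=J\{J,J\}^s+J\{J,J\}^{s-2}+J\{J,J\}^{s-4}+\cdots ,
\]
the exponents being nonnegative. Thus $E_0=J$, and the weights in $E_s$ have the parity of $s$. Every Lie monomial lies in $J$ or in $\{J,J\}$, so each element of $P_w$ lies in some $E_s$ with $s\equiv w\pmod 2$.

\begin{thm}\label{thm:poisson}
Let $u\in P_w$, and let $s\geq0$ have the parity of $w$. Then $u\in E_s$ if and only if $\varphi_j(u)=0$ whenever $2j>w+s$.
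\end{thm}

Before proving this, we derive the two criteria from it.

\begin{lem}\label{lem:lift}
(a) Each element of $J\cap P_{2i}$ is the symbol of an element of $M_{2i+1}$, and also the symbol of a Jordan element.

(b) Each element of $\{J,J\}\cap P_{2i+1}$ is the symbol of an element of $L_{2i+2}$. In particular, $\{J,J\}$ is spanned by iterated brackets of an even number of elements of $\Oc$.

(c) Let $k=\lfloor(m-1)/2\rfloor$ and $w\geq m-1$. Each element of $E_{w-2k}\cap P_w$ is the symbol of an element of $M_m\cap F^w$.
\end{lem}

\pf Parts (a) and (b) follow by induction on the construction of $J$. We use \eqref{eq:BJ}, \eqref{eq:MM} and the fact that $[[a,b],c]$ is a Jordan polynomial in $a,b,c$.

For (c), consider a product in $J\{J,J\}^{s}$ of weight $w=2k'+s$, where $k'\geq k$. By (a), (b), \eqref{eq:GL} and \eqref{eq:BJ}, it is the symbol of an element of $M_{2k'+2}$ if $s\geq1$, and of $M_{2k'+1}=M_{w+1}$ if $s=0$. Both ideals lie in $M_m$. \qed

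\vskip .2cm

\noindent {\sl Proof of sufficiency in Theorems \ref{thm:lcs} and \ref{thm:jordan}:} Let $a\neq0$ be homogeneous and satisfy the conditions. Let $w$ be maximal with $a\in F^w$, and let $u\in P_w$ be the symbol.

In Theorem \ref{thm:lcs} we have $w\geq m-1$ and $\varphi_j(u)=0$ for $w-j<k$. So $u\in E_{w-2k}$ by Theorem \ref{thm:poisson}, and $u$ is the symbol of some $a'\in M_m$.

In Theorem \ref{thm:jordan} the weight $w$ is even, because reversal acts on $P_w$ by $(-1)^w$. Also $\varphi_j(u)=0$ for $w-j<j$. So $u\in E_0=J$, and $u$ is the symbol of a Jordan element $a'$.

In both cases $a-a'$ lies in $F^{w+1}$ and satisfies the conditions, by the necessity. The filtration is finite in each degree, so we conclude by descending induction on $w$. \qed

\subsection{Reduction to a quadratic algebra.}\label{subsec:reduction}

For $u\in P_w$ and $s\equiv w\pmod2$ put $\lambda_s(u)=\varphi_{(w+s)/2}(u)$. For $a\in J$ write $\bar a=\lambda_0(a)$.

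\begin{lem}\label{lem:lead}
If $u\in E_s\cap P_w$, then $\varphi(u)$ has degree at most $(w+s)/2$ in $t$. For elements $a_i,a,b,c$ of $J$ we have
\[
\lambda_s\bigl(a_0\{a_1,a_2\}\cdots\{a_{2s-1},a_{2s}\}\bigr)=\bar a_0\,d\bar a_1\cdots d\bar a_{2s},
\]
\[
d\lambda_0\{\{a,b\},c\}=\{d\bar a\,d\bar b,\,d\bar c\}.
\]
\end{lem}

\pf By \eqref{eq:bracket-t} and $d(d\alpha\,d\beta)=0$,
\[
\{\{\alpha,\beta\}_t,\gamma\}_t=\{\{\alpha,\beta\},\gamma\}+t\bigl(\{d\alpha\,d\beta,\gamma\}+d\{\alpha,\beta\}\,d\gamma\bigr).
\]
So a triple bracket raises the weight by $2$ and the degree in $t$ by at most $1$. This gives the bound for $s=0$ by induction, and also the last formula. The rest follows from \eqref{eq:bracket-t}. \qed

\vskip .2cm

Put $T=\Pi(J/\kk)$, and let $\dd a\in T$ be the class of $a\in J$. Let $\ren$ be the kernel of the map $S^2T=\Lambda^2(J/\kk)\to P$ given by $\dd a\,\dd b\mapsto\{a,b\}$. We form the quadratic supercommutative algebra
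\be\label{eq:B}
B=S(T)/(\ren),\qquad B_1=T,\quad B_2=\{J,J\}.
\ee
As $d\bar a\,d\bar b=\lambda_1\{a,b\}$, there is a homomorphism of algebras
\[
\sigma:B\longrightarrow\wP,\qquad \dd a\longmapsto d\bar a .
\]

\begin{thm}\label{thm:sigma}
The map $\sigma$ is injective on $B_r$ for $r\geq4$.
\end{thm}

\begin{prop}\label{prop:reduction}
Theorem \ref{thm:sigma} implies Theorem \ref{thm:poisson}. It also implies that for $s\geq2$ the space $E_s/E_{s-2}$ has a subspace isomorphic to $B_{2s}$ with quotient $B_{2s+1}$.
\end{prop}

\pf Let $s\geq2$ and $E'_s=\{J,J\}^s+E_{s-2}\subset E_s$. For $a,b,c\in J$ we have
\[
2\{a,b\}\{a,c\}=\{\{a^2,b\},c\}-2a\{\{a,b\},c\}\in J,\qquad 2a\{a,b\}=\{a^2,b\}.
\]
So the product $\{a_1,a_2\}\cdots\{a_{2s-1},a_{2s}\}$ is alternating modulo $E_{s-2}$, and its product with $a_0$ is alternating in $a_0,\dots,a_{2s}$ modulo $E'_s$. These expressions define surjections
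\[
B_{2s}\longrightarrow E'_s/E_{s-2},\qquad B_{2s+1}\longrightarrow E_s/E'_s .
\]
By Lemma \ref{lem:lead}, the maps $\lambda_s$ and $d\lambda_s$ are defined on the first and second target respectively, and both composites equal $\sigma$. So the two surjections are bijective, and $\lambda_s$ is injective on $E_s/E_{s-2}$.

The ``only if" part of Theorem \ref{thm:poisson} is contained in Lemma \ref{lem:lead}. For the converse, let $s'$ be minimal with $u\in E_{s'}$ and $s'\equiv w\pmod 2$. If $s'>s$, then $s'\geq2$ and $\lambda_{s'}(u)=0$. Hence $u\in E_{s'-2}$, a contradiction. \qed

\section{The Poisson envelope of a triple system.}

\subsection{The statement.}

\begin{Defi}
Let $T$ be a superspace, $\ren\subset S^2T$ a subspace and $B=S(T)/(\ren)$. A {\em triple system} on these data is an even map $B_2\otimes T\to T$, written $[v,c]$, such that for $a,c\in T$ and $v,v'\in B_2$:

(T1) $[a^2,a]=0$;

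(T2) $[v,-]$ extends to a derivation of $B$, and $[v,v']=-[v',v]$;

(T3) $[v,[v',c]]-[v',[v,c]]=[[v,v'],c]$.

\noindent Its {\em Poisson envelope} $Z$ is the Poisson superalgebra generated by $T$ with the relations $\ren=0$ and $\{ab,c\}=[ab,c]$.
\end{Defi}

For even $T$ the axioms say that $B_2\oplus\Pi T$ is a Lie superalgebra. The algebra \eqref{eq:B} carries the triple system $[v,\dd c]=\dd\{v,c\}$, by the Jacobi identity in $P$. We grade $Z$ by giving $T$ the degree $1$ and the bracket the degree $-2$.

\begin{thm}\label{thm:envelope}
The natural homomorphism $B\to Z$ is surjective in degrees $\geq2$ and bijective in degrees $\geq4$.
\end{thm}

We write the proof for even $T$, following the conventions of \S\ref{subsec:conv}.

\vskip .2cm

\noindent {\sl Proof of surjectivity:} Let $B'\subset Z$ be the image of $B$. In any Poisson algebra,
\be\label{eq:csq}
c^2\{a,b\}=c\{ca,b\}-\tfrac12a\{c^2,b\}.
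\ee
So $\{a,b\}B'_2\subset B'_2$ for $a,b\in T$, and therefore $\{a,B'_r\}\subset B'_{r-1}$ for $r\geq3$. From $\{a,l\}\Theta=\{a,l\Theta\}-l\{a,\Theta\}$ we see by induction that $lB'_{2+e}\subset B'_2$ for each Lie monomial $l$ of degree $-e\leq0$. The algebra $Z$ is spanned by products of such monomials and elements of $T$. In a product of degree $\geq2$ the monomials can be absorbed into $B'$ one at a time. \qed

\vskip .2cm

For injectivity it is enough to construct some Poisson algebra in which the relations of $Z$ hold and into which $B_{\geq4}$ embeds. This occupies the rest of the chapter.

\subsection{Expressions with one bracket.}

\begin{lem}\label{lem:one}
There is an $S(T)$-linear map $S^{\geq2}T\otimes\Lambda^2T\to B$, written $\Theta\{a,b\}$ and of the same degree as $\Theta$, such that
\be\label{eq:one}
\Theta\,[ab,c]=(\Theta a)\{b,c\}+(\Theta b)\{a,c\},\qquad \Theta\in S^{\geq1}T .
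\ee
\end{lem}

\pf Let $N=(S^2T\otimes T)/S^3T$, the Schur functor $\Sigma^{2,1}T$. Denote the class of $ab\otimes c$ by $\langle ab,c\rangle$. By (T1), the triple system gives an $S(T)$-linear map $S(T)\otimes N\to B$. There is also the $S(T)$-linear map
\[
\kappa:S(T)\otimes N\to S(T)\otimes\Lambda^2T,\qquad\langle ab,c\rangle\mapsto a\otimes(b\wedge c)+b\otimes(a\wedge c).
\]
By \eqref{eq:csq}, its image contains $S^{\geq2}T\otimes\Lambda^2T$. So we must show that $\Ker\kappa$ maps to zero in $B$. The elements
\[
\rho(ab,ce)=c\langle ab,e\rangle+e\langle ab,c\rangle+a\langle ce,b\rangle+b\langle ce,a\rangle
\]
lie in $\Ker\kappa$, and they map to zero in $B$ by (T2). We claim that they generate $\Ker\kappa$.

This is a statement about polynomial functors, so let $T$ have a finite basis $e_1,e_2,e_3,\dots$. The map $\kappa$ is injective on $N$. For $r\geq2$, Pieri's rule shows that the kernel of $S^{r-1}T\otimes N\to S^rT\otimes\Lambda^2T$ is $\Sigma^{r,2}\oplus\Sigma^{r-1,2,1}$, the second summand being absent for $r=2$.

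For $r=2$ it suffices to note that $\rho(e_1^2,e_2^2)\neq0$. For $r=3$, the kernel has a 3-dimensional space of weight $(2,2,1)$, which meets both summands. It contains
\[
e_1\rho(e_2^2,e_1e_3),\qquad e_2\rho(e_1^2,e_2e_3),\qquad e_3\rho(e_1^2,e_2^2).
\]
These are linearly independent. Indeed, only the first has a nonzero coefficient at $e_1^2\in S^2T$, only the second has one at $e_2^2$, and the third is nonzero. This settles $r=3$. For $r>3$, multiply the two highest weight vectors for $r=3$ by $e_1^{r-3}$. \qed

\vskip .2cm

For $a,b,b_i\in T$ and $r\geq3$ put
\[
n_{ab}(\Theta)=\Theta\{a,b\},\qquad X_a(b_1\cdots b_r)=\sum_i(b_1\cdots\widehat{b_i}\cdots b_r)\{a,b_i\}.
\]
These are maps from $S^{\geq2}T$ and $S^{\geq3}T$ to $B$, of degrees $0$ and $-1$.

The map $n_{ab}$ descends to $B_{\geq4}$, because $(\rho\Theta)\{a,b\}=\rho\cdot(\Theta\{a,b\})=0$ for $\rho\in\ren$ and $\deg\Theta\geq2$. The map $X_a$ descends to $B_{\geq5}$. Indeed, let $\deg\Theta\geq 3$. The terms of $X_a(\rho\Theta)$ with $b_i$ taken from $\rho$ add up to $-\Theta[\rho,a]=0$ by \eqref{eq:one}, and the other terms are multiples of $\rho$.

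\subsection{Fractions.}

\begin{Defi}
A {\em fraction} of degree $-e\leq0$ is a linear map $\mu:B_{\geq4+e}\to B$ with the following property. For each $\Theta\in B_{2+e}$ there is $v\in B_2$ such that
\[
\mu(\Theta\Theta')=v\,\Theta'\qquad\text{for all }\Theta'\in B_{\geq2}.
\]
We denote the space of such maps by $C_{-e}$, and put $C=\bigoplus_{e\geq0}C_{-e}$.
\end{Defi}

A fraction is $B$-linear. The identity and the maps $n_{ab}$ lie in $C_0$.

\begin{lem}
(a) Composition makes $C$ a commutative graded algebra.

(b) The formula $\delta_a\mu=X_a\mu-\mu X_a$ defines a derivation of $C$ of degree $-1$.
\end{lem}

\pf (a) Let $\mu\in C_{-e}$ and $\mu'\in C_{-e'}$. Applying the definition first to $\mu'$ and then to $\mu$ shows that $\mu\mu'\in C_{-e-e'}$. The domain of $\mu\mu'$ is spanned by products $\Theta\Theta'\Theta''$ with $\deg\Theta=2+e$ and $\deg\Theta'=2+e'$. Let $v$ correspond to $\mu,\Theta$, and $v'$ to $\mu',\Theta'$. Then both $\mu\mu'$ and $\mu'\mu$ send this product to $vv'\Theta''$. This is the origin of the number $4=2+2$ in the theorem.

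(b) We only have to check that $\delta_a\mu$ is a fraction. Let $\Theta$ be a monomial of degree $3+e$. There is $\Theta^\mu\in S^3T$ such that $\mu(\Theta\Theta'')=\Theta^\mu\Theta''$ whenever $\deg\Theta''\geq1$. Let $\Theta'=b_1\cdots b_p$ with $p\geq2$, and let $\Theta'_i$ be this product with $b_i$ omitted. Then
\begin{align*}
X_a\mu(\Theta\Theta')&=X_a(\Theta^\mu)\,\Theta'+\textstyle\sum_in_{ab_i}(\Theta^\mu\Theta'_i),\\
\mu X_a(\Theta\Theta')&=\mu\bigl(X_a(\Theta)\,\Theta'\bigr)+\textstyle\sum_i\mu\,n_{ab_i}(\Theta\Theta'_i).
\end{align*}
The two sums are equal by (a). Further, $X_a(\Theta^\mu)\in B_2$ and $X_a(\Theta)\in B_{2+e}$. So the difference is $v\Theta'$ with $v\in B_2$ independent of $\Theta'$. \qed

\vskip .2cm

Extend $\delta_a$ to a derivation of the graded algebra $R=S(T)\otimes C$ by $\delta_ab=n_{ab}$. Define $\ev:R_{\geq4}\to B_{\geq4}$ by $\Theta\otimes\mu\mapsto\mu(\Theta)$. Then
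\[
\ev(b\nu)=b\ev(\nu),\qquad\ev(\mu\nu)=\mu(\ev(\nu)),\qquad\ev(\delta_a\nu)=X_a\ev(\nu),
\]
provided that $\nu$ and the argument on the left have degree $\geq4$.

Let $I\subset R$ be spanned by the homogeneous $\nu$ such that $\ev(\Theta\nu)=0$ for all homogeneous $\Theta\in S(T)$ with $\deg(\Theta\nu)\geq4$. The first two formulas show that $I$ is an ideal. The third shows that it is stable under the $\delta_a$, since $\Theta\,\delta_a\nu=\delta_a(\Theta\nu)-\nu\,\delta_a\Theta$. So $Z'=R/I$ is a commutative graded algebra with derivations $\delta_a$.

\begin{lem}\label{lem:Z}
(a) There is a homomorphism $B\to Z'$, bijective in degrees $\geq4$.

(b) If $\nu\in Z'_r$ and $S^pT\cdot\nu=0$ with $p+r\leq4$, then $\nu=0$.

(c) If $\nu\in Z'_r$ with $r\leq2$, then $S^{2-r}T\cdot\nu$ lies in the image of $B_2$.

(d) In $Z'$ we have $[ab,c]=a\,n_{bc}+b\,n_{ac}=-\delta_c(ab)$.

(e) A derivation $D$ of $Z'$, homogeneous of degree $\leq2$, which vanishes on $T$, is zero.
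\end{lem}

\pf Parts (a) and (b) follow from the definition of $I$, part (c) from the definition of a fraction, and part (d) from \eqref{eq:one}. For (e), let $\mu\in C_{-e}$ and $\Theta\in S^{2+e}T$. By (c), $\Theta\,D\mu=D(\Theta\mu)=0$. This element has degree $\leq4$, so $D\mu=0$ by (b). \qed

\subsection{The Poisson bracket.}

Call a homogeneous $\nu\in Z'$ of degree $\leq2$ {\em Hamiltonian} if there is a derivation $D_\nu$ of $Z'$, of degree $\deg\nu-2$, such that $D_\nu b=-\delta_b\nu$ for all $b\in T$. This derivation is unique by Lemma \ref{lem:Z}(e). Each $a\in T$ is Hamiltonian, with $D_a=\delta_a$. For a monomial $\Theta=b_1\cdots b_p$ of any degree we put $D_\Theta=\sum_i(b_1\cdots\widehat{b_i}\cdots b_p)\,\delta_{b_i}$, and we extend this linearly to $S(T)$.

\begin{lem}\label{lem:ham}
(a) If $\mu,\nu$ are Hamiltonian of degrees $\leq1$, then $D_\mu\nu=-D_\nu\mu$.

(b) The element $n_{ab}$ is Hamiltonian, with derivation $[\delta_a,\delta_b]$.

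(c) If $\mu$ is Hamiltonian of degree $\leq1$, then so is $\delta_a\mu$, with derivation $[\delta_a,D_\mu]$.
\end{lem}

\pf (a) By the Leibniz rule, $D_\mu\Theta=-D_\Theta\mu$ for $\Theta\in S(T)$. Take $\Theta$ of degree $2-\deg\nu$. By Lemma \ref{lem:Z}(c), $\Theta\nu$ is the image of some $v\in S^2T$. The derivations $D_v$ and $\Theta D_\nu+\nu D_\Theta$ have degree $0$ and agree on $T$, so they are equal. Now $D_\mu(\Theta\nu)=-D_v\mu$ gives $\Theta(D_\mu\nu+D_\nu\mu)=0$. This element has the degree of $\mu$, so Lemma \ref{lem:Z}(b) applies.

(b) We must show that the alternating expression
\[
\Jc(a,b,c)=\delta_an_{bc}+\delta_bn_{ca}+\delta_cn_{ab}\in Z'_{-1}
\]
vanishes. By Lemma \ref{lem:Z}(d), the derivation $D_v$, $v\in S^2T$, agrees with $[v,-]$ on the image of $B$. So (T3) for $v=a^2$, $v'=b^2$ reads
\[
a\,\delta_a(b\,n_{bc})-b\,\delta_b(a\,n_{ac})=-\delta_c(ab\,n_{ab}).
\]
On expanding, the terms quadratic in $n$ cancel, and we get $ab\,\Jc(a,b,c)=0$.

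Polarize in $b$ and set one of the two new arguments equal to $a$. This gives $a^2\Jc(a,b,c)=0$. Polarizing this identity gives $e^2\Jc(a,b,c)+2ea\,\Jc(e,b,c)=0$ for $e\in T$. Multiplying by $e$, we obtain $e^3\Jc(a,b,c)=0$. So $\Jc=0$ by Lemma \ref{lem:Z}(b).

(c) By (a) and (b),
\[
[\delta_a,D_\mu]b=-\delta_a\delta_b\mu-D_\mu n_{ab}=-\delta_a\delta_b\mu+[\delta_a,\delta_b]\mu=-\delta_b\delta_a\mu .\qed
\]

\vskip .2cm

\noindent {\sl End of the proof of Theorem \ref{thm:envelope}:} Let $\hen\subset Z'$ be spanned by the elements $\delta_{a_1}\cdots\delta_{a_p}b$, $p\geq0$. By Lemma \ref{lem:ham}(c), each of them is Hamiltonian, and its derivation is a Lie polynomial in the $\delta_a$. So $\{\mu,\nu\}=D_\mu\nu$ is an operation on $\hen$. It is skew by Lemma \ref{lem:ham}(a).

The equality $D_{\delta\nu}=[\delta,D_\nu]$, $\nu\in\hen$, holds for $\delta=\delta_a$. Hence it holds for all Lie polynomials $\delta$ in the $\delta_a$. For $\delta=D_\mu$ it is the Jacobi identity.

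Thus $\hen$ is a Lie algebra, and it acts on $Z'$ by derivations extending the adjoint action. The kernel of $S(\hen)\to Z'$ is then a Poisson ideal, so the subalgebra generated by $\hen$ is a Poisson algebra. By Lemma \ref{lem:Z}(a) and (d), it satisfies the relations of $Z$, and $B_{\geq4}$ embeds into it. \qed

\section{The Poisson envelope of closed forms.}

\subsection{The statement.}

Let $Y$ be the Poisson superalgebra generated by $\Pi(\Oc/\kk)$, whose elements we write $\dd f$, with the relations
\be\label{eq:cyc}
\dd f\,\dd(gh)+\dd g\,\dd(hf)+\dd h\,\dd(fg)=0,\qquad f,g,h\in\Oc .
\ee
It is graded by weight. It is also graded by degree, where $\dd f$ has degree $1$ and the bracket has degree $-2$. The rule $\dd f\mapsto df$ defines a Poisson homomorphism $Y\to\wP$.

\begin{thm}\label{thm:closed}
The map $Y\to\wP$ is injective in degrees $\geq2$.
\end{thm}

We first treat the weight $0$ part $Y^0$. Let $\Ocl\subset\Omega$ be the algebra of closed forms, graded by the degree of forms.

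\begin{lem}
The map $Y^0\to\Ocl$ is an isomorphism.
\end{lem}

\pf Let $r\geq1$. By \eqref{eq:cyc}, the rule $f_1\,df_2\cdots df_r\mapsto\dd f_1\cdots\dd f_r$ respects the Leibniz relations. So it defines a surjection $\Omega^{r-1}\to Y^0_r$. This surjection kills the exact forms, and the constants if $r=1$. Its composite with $Y^0\to\Omega$ is $d$. The Poincar\'e lemma finishes the proof. \qed

\subsection{K\"ahler differentials of the algebra of closed forms.}

For a supercommutative algebra $R$, let $\partial:R\to\Kc(R)$ be the universal even derivation. The tensor power $\Kc(\Ocl)^{\otimes q}$ over $\Ocl$ is spanned by the elements $\omega\,\partial df_1\otimes\cdots\otimes\partial df_q$. We call the degree of $\omega$ the {\em coefficient degree}.

\begin{prop}\label{prop:kahler}
The map $\Kc(\Ocl)^{\otimes q}\to\Kc(\Omega)^{\otimes q}$ is injective in coefficient degrees $\geq2$.
\end{prop}

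We prove this for purely odd $V$ of arbitrary dimension $N$. Then $S=S(dV)$ is a polynomial ring, with irrelevant ideal $\men$, and $(\Omega,d)$ is the Koszul complex of $S$.

Write $\Ocl=\bigoplus_p\Ocl_{(p)}$, where $p$ is the degree in the letters of $V$. Then $\Ocl_{(0)}=S$. For $p\geq1$, the $S$-module $\Ocl_{(p)}$ is generated in degree $1$, and a tail of the Koszul complex is a linear free resolution of it. Away from the origin the Koszul complex is locally split exact, so $\Ocl$ is there locally a direct summand of the free module $\Omega$. We denote by $\mathsf R$ the module $\Ocl_{(1)}\subset S\otimes V$, regraded so that its generators $d(xy)$ have degree $0$.

\begin{lem}\label{lem:reg}
Let $b\geq0$ and $\mathsf W_b=\Ocl\otimes_S\mathsf R^{\otimes_Sb}$. All the local cohomology modules $H^j_\men(\mathsf W_b)$ vanish in degrees $\geq2$. The natural map $\mathsf W_b\to\Omega\otimes V^{\otimes b}$ is injective in degrees $\geq2$.
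\end{lem}

\pf We argue as in \cite{GLP}. The tensor product of the resolutions is a complex $C_\bullet$ of free $S$-modules with $H_0=\mathsf W_b$. The module $C_i$ is generated in degrees $\leq i+1$, and $H_i$ has finite length for $i>0$.

Consider the two spectral sequences for the local cohomology of $C_\bullet$. In one of them $H^j_\men(H_0)$ survives, since $H^l_\men(H_i)=0$ for $l,i>0$. The other shows that it is a subquotient of $H^N_\men(C_{N-j})$, which vanishes in degrees $>1-j$. This proves the first claim.

The map in the second claim is injective away from the origin. So its kernel lies in $H^0_\men(\mathsf W_b)$. \qed

\vskip .2cm

\noindent {\sl Proof of Proposition \ref{prop:kahler}:} Let $\Kc'$ be the $\Ocl$-module with generators $\partial dx$ and $\partial d(xy)$, for $x,y\in V$, and with the relations obtained by applying $\partial$ to \eqref{eq:cyc} with $f,g,h\in V$. It maps to $\Kc(\Ocl)$.

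\vskip .2cm

\noindent {\bf Step 1:} {\em $\Kc'^{\otimes q}\to\Kc(\Ocl)^{\otimes q}$ is onto in coefficient degrees $\geq2$.} Every closed form of degree $\geq2$ lies in $dV\cdot\Ocl$. So, by induction on the degrees of the $f_i$, it suffices to prove the following. For $n\geq3$ the element
\[
\psi(x;y_1,\dots,y_n)=dx\ \partial d(y_1\cdots y_n)
\]
is a combination of elements $\omega\,\partial dg$ with $\deg g<n$.

Apply $\partial$ to \eqref{eq:cyc} for the triple $x,\ y_1,\ y_2\cdots y_n$. We find that, modulo such combinations, $\psi$ is skew in $x$ and $y_1$. It is also symmetric in $y_1$ and $y_2$. Therefore it is zero modulo such combinations.

\vskip .2cm

\noindent {\bf Step 2:} {\em $\Kc'^{\otimes q}\to\Kc(\Omega)^{\otimes q}$ is injective in coefficient degrees $\geq2$.} Filter both sides by the number of factors of the form $\partial dx$. The quotient of $\Kc'$ by the $\partial dx$ has the generators $\partial d(xy)$ and the Koszul relations, so it is $\Ocl\otimes_S\mathsf R$. Hence each layer of $\Kc'^{\otimes q}$ is a quotient of a sum of $\binom qb$ modules
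\be\label{eq:layers}
\mathsf W_b\otimes(dV)^{\otimes(q-b)} .
\ee
On the other side, $\Kc(\Omega)$ is free on the $\partial x$ and $\partial dx$. The resulting map from \eqref{eq:layers} to the corresponding layer of $\Kc(\Omega)^{\otimes q}$ is induced by $\mathsf W_b\to\Omega\otimes V^{\otimes b}$. It is injective in degrees $\geq2$ by Lemma \ref{lem:reg}.

\vskip .2cm

The two steps prove the proposition. They also show that, in coefficient degrees $\geq2$, the layers of $\Kc(\Ocl)^{\otimes q}$ are exactly the sums of the modules \eqref{eq:layers}. \qed

\subsection{Proofs of Theorems \ref{thm:closed} and \ref{thm:sigma}.}

\noindent {\sl Proof of Theorem \ref{thm:closed}:} Fix the weight $k$. The weight $k$ part of $Y$ is spanned by the products $\omega\,l_1\cdots l_p$, where $\omega\in\Ocl$ and the $l_i$ are Lie monomials of length $\geq2$ in elements of $\Ocl$. Here $p\leq k$, and the total number of entries is $q=k+p$. Let $Y^{(p)}$ be spanned by the products with at least $p$ monomials.

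By the Leibniz rule, such a product is a derivation in each entry modulo $Y^{(p+1)}$. Let $\mathsf M$ be the multilinear part of $S^p(\FL_{\geq2})$ in $q$ letters. We obtain a surjection
\be\label{eq:gr}
\bigl(\mathsf M\otimes\Kc(\Ocl)^{\otimes q}\bigr)_{S_q}\longrightarrow Y^{(p)}/Y^{(p+1)} .
\ee
The same construction applies to $\wP$, with $\Omega$ in place of $\Ocl$. There it gives an isomorphism, because $\wP=\Omega\otimes S(\FL_{\geq2}(V\oplus dV))$.

In degree $r$, the coefficient degree in \eqref{eq:gr} is $r+2k-q=r+k-p\geq r$. So for $r\geq2$ the composite of \eqref{eq:gr} with the map to $\wP^{(p)}/\wP^{(p+1)}$ is injective, by Proposition \ref{prop:kahler}. Hence \eqref{eq:gr} is bijective in these degrees, and $Y\to\wP$ is injective on each layer. \qed

\vskip .2cm

\noindent {\sl Proof of Theorem \ref{thm:sigma}:} Let $Z$ be the Poisson envelope of the triple system \eqref{eq:B}. By Lemma \ref{lem:lead}, $\sigma$ factors through a Poisson homomorphism $Z\to\wP$. Since $\{f,gh\}+\{g,hf\}+\{h,fg\}=0$, the relations \eqref{eq:cyc} hold in $B$. So we have homomorphisms $Y\to Z\to\wP$. Their composite is the map of Theorem \ref{thm:closed}, because $\bar f=f$ for $f\in\Oc$.

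We claim that $Y\to Z$ is onto in degrees $\geq2$. By Lemma \ref{lem:lift}(b), $B_2$ is spanned by products $\dd l\,\dd f$, where $f\in\Oc$ and $l$ is an iterated bracket of an odd number of elements of $\Oc$. The relation $\dd\{\{a,b\},c\}=\{\dd a\,\dd b,\dd c\}$ of $Z$ shows that $\dd l$ comes from $Y$. So the image of $B_2$ comes from $Y$.

The same is true for $B_3$, because $\dd a\,\dd l\,\dd f\in B_2\,\dd f$. It is then true for all $B_r$ with $r\geq2$, as they are spanned by products of elements of $B_2$ and $B_3$. The claim now follows from Theorem \ref{thm:envelope}.

By Theorem \ref{thm:closed}, for $r\geq2$ the map $Y_r\to Z_r$ is therefore bijective and $Z_r\to\wP$ is injective. For $r\geq4$, Theorem \ref{thm:envelope} gives
\be\label{eq:BY}
B_r\simeq Z_r\simeq Y_r\subset\wP .\qed
\ee

This completes the proofs of Theorems \ref{thm:poisson}, \ref{thm:lcs} and \ref{thm:jordan}.

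\section{Characters.}\label{sec:char}

\subsection{The layers of the free Poisson algebra.}

We write characters of $GL(V)$ as series in the power sums $p_i$, and use plethystic notation \cite{Ma}. Thus $X=p_1$ is the class of $V$, an odd space enters with a minus sign, and $\Exp$ is the class of the symmetric algebra. By Witt's formula, the free Poisson superalgebra on a superspace of class $G$ has the class
\[
\mathbf P[G]=\prod_{i\geq1}\bigl(1-q^ip_i[G]\bigr)^{-\nu_i},\qquad\nu_i=\frac1i\sum_{e|i}\mu(e)\,q^{-i/e}.
\]
Here $q$ marks the weight and $\mu$ is the M\"obius function. So $\ch P_w$ is the coefficient of $q^w$ in $\mathbf P[X]$.

For $s=j-k\geq2$, let $Q_{j,k}$ be the part of $E_s/E_{s-2}$ of weight $j+k$.

\begin{thm}\label{thm:char}
The character of $Q_{j,k}$ is the coefficient of $y^{-2j}q^k$ in
\[
(1-y)\prod_{i\geq1}\Bigl(1-q^i\bigl(y^i+(1-y^{-i})\,p_i\bigr)\Bigr)^{-\nu_i}.
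\]
The product is expanded in nonnegative powers of $q$, of the $p_i$, and of $y$, with finitely many negative powers of $y$ allowed in each coefficient. The multilinear part of $Q_{j,k}$ in $n$ letters has dimension
\[
q_{j,k}(n)=\sum_{i=0}^k(-1)^i\binom{n+i-1}{i}\binom{n}{2j+i}\,c(n,n-k+i),
\]
where the $c(n,l)$ are the unsigned Stirling numbers of the first kind.
\end{thm}

\pf By Proposition \ref{prop:reduction} and \eqref{eq:BY}, $Q_{j,k}$ is an extension of the weight $k$ parts of $Y_{2s}$ and $Y_{2s+1}$. We compute the class of the weight $k$ part of $Y_r$ for $r\geq2$. Its image in $\wP$ consists of forms of degree $g=r+2k$.

First let $V$ be odd, and let $X$ be the class of the even space $dV$. On $\PP=\operatorname{Proj}S$ let $y$ be the class of $\Oc_\PP(1)$. The bundle $\Rc=\Ker\{dV\otimes\Oc_\PP\to\Oc_\PP(1)\}$ has the class $X-y$. The submodules $\Ocl_{(1)}\subset S\otimes V$ and $\Ocl\subset\Omega$ define the sheaves $\Pi\Rc$ and $S(\Pi\Rc)$.

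By \eqref{eq:gr}, \eqref{eq:layers} and Lemma \ref{lem:reg}, the required class is the equivariant Euler characteristic $\chi$ of a bundle on $\PP$. In this bundle each entry of a Lie monomial is of one of two kinds. It lies either in $\Pi\Rc$, or in $dV$, and in the second case it lowers the twist, initially $g$, by one. So with $G=y-X+X/y$, the class of the bundle is the coefficient of $q^k$ in
\[
y^g\,\Exp(y-X)\,\frac{\mathbf P[G]}{\Exp(G)}\ =\ y^g\,\Exp(-X/y)\,\mathbf P[G].
\]
There are at most $2k\leq g$ entries, so this coefficient involves only nonnegative powers of $y$. For $a\geq0$ we have $\chi(y^a)=\ch S^a(dV)$, which is the constant term of $y^a\Exp(X/y)$. So the required class is the coefficient of $y^{-g}q^k$ in $\mathbf P[G]$.

To return to even $V$ we replace $X$ by $-X$, so that $G=y+(1-y^{-1})X$. Our space now has the parity of $g$, so its character is $(-1)^g$ times that coefficient. Adding the cases $g=2j$ and $g=2j+1$ gives the first formula.

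For the second, put $p_1=z$ and $p_i=0$ for $i>1$. Since $\mathbf P[y]=(1-y)^{-1}$, the series becomes
\[
\Bigl(1-\frac{q(1-y^{-1})z}{1-qy}\Bigr)^{-1/q}.
\]
The coefficient of $z^n/n!$ is $(1-y^{-1})^n(1-qy)^{-n}\prod_{i<n}(1+iq)$. It remains to take the coefficient of $y^{-2j}q^k$. \qed

\begin{cor}\label{cor:char}
With $k=\lfloor(m-1)/2\rfloor$ we have
\[
\ch(A/M_m)=\sum_{w\leq m-2}\ch P_w\ +\sum_{0\leq i<k}\ \sum_{j\geq m-1-i}\ch Q_{j,i},
\]
\[
\ch\SJ(V)=\frac12\Bigl(\frac1{1-p_1}+\frac{1+p_1}{1-p_2}\Bigr)-\sum_{i\geq0}\ \sum_{l\geq1}\ch Q_{i+2l,\,i}.
\]
In particular, for $n\geq2$ the multilinear Jordan elements in $n$ letters form a space of dimension $n!/2-\sum_{i\geq0,\,l\geq1}q_{i+2l,i}(n)$.
\end{cor}

\pf By the proofs of the two criteria, the symbols of elements of $M_m$ in weight $w\geq m-1$ form the space $E_{w-2k}\cap P_w$, and the symbols of Jordan elements form $J$. The first term in the second formula is the character of the even weight part of $P$, i.e., of the elements of $A$ fixed by reversal. \qed

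\begin{ex}
The space $Q_{j,0}$ is $\Omega^{2j}$. For $m=3$ we recover the character of the even forms, as in \cite{FS}. For $m=4$ the multilinear part of $A/M_4$ has dimension $2^{n-1}+2\binom n3+2\binom n4$, as in \cite{Vo}. For Jordan elements in $8$ letters we get
\[
20160-(q_{2,0}+q_{4,0}+q_{3,1}+q_{4,2})(8)=20160-(70+1+720+322)=19047 .
\]
\end{ex}

\subsection{The Lie series.}

Write $W(n)$ for the multilinear part in $n$ letters of a polynomial functor $W$. The following supplement uses only \eqref{eq:BJ}. Together with Theorem \ref{thm:lcs} and Corollary \ref{cor:char}, it describes all the $L_m$.

\begin{prop}\label{prop:L}
Let $m\geq3$ be odd. Then
\[
L_m=M_m\cap[A,A],\qquad L_{m+1}=[V,M_m],\qquad\ch(L_m/L_{m+1})=(1-p_1)\ch M_m .
\]
Moreover, $\dim L_m(n)=\dim M_m(n)-\dim M_m(n-1)$ and $\dim L_{m+1}(n)=(n-1)\dim M_m(n-1)$.
\end{prop}

\pf The second equality follows from \eqref{eq:BJ} and the identity $[ab,u]=[a,bu]+[b,ua]$. We work in the multilinear part, and we claim that for each letter $x$,
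\be\label{eq:front}
M_m=xM_m+L_m .
\ee

Let $f_i\in M_{m_i}$, $i=0,\dots,3$, with all $m_i$ odd and $\sum m_i=m+1$. Consider $f_0[f_1,[f_2,f_3]]$ modulo $L_m$. With $v=[f_2,f_3]$ we have
\[
f_0[f_1,v]+f_1[f_0,v]=[f_0f_1,v]+[f_1,[f_0,v]]\in L_m
\]
by \eqref{eq:BJ} and \eqref{eq:MM}. So our expression is skew in $f_0,f_1$. It is also skew in $f_2,f_3$ and satisfies the cyclic identity in $f_1,f_2,f_3$. Hence it has the symmetries of a curvature tensor, and modulo $L_m$
\[
f_0[f_1,[f_2,f_3]]\equiv f_3[f_2,[f_1,f_0]]\equiv[f_2,[f_1,f_0]]\,f_3 .
\]

The ideal $M_m$ is spanned by the elements $f_0[f_1,[\dots,[f_{m-1},f_m]\dots]]$, where the $f_i$ are words and $x$ occurs in $f_0$ or in $f_m$. In the second case, repeated use of the last congruence brings $f_m$ to the front. Finally, for $l\in L_m$ we have $axb\,l\equiv xb\,l\,a$ modulo $[A,M_m]\subset L_m$. This proves \eqref{eq:front}.

The words beginning with $x$ form a basis modulo $[A,A]$. So \eqref{eq:front} gives $L_m=M_m\cap[A,A]$. It also identifies $\overline M=M_m/L_m$, a subspace of $A/[A,A]$, with $M_m(n-1)$.

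Next, $\sum_x[x,u_x]=0$ if and only if there is a class in $A/[A,A]$ represented by $xu_x$ for every $x$. By \eqref{eq:front}, all the $u_x$ lie in $M_m$ if and only if this class lies in $\overline M$. We thus have exact sequences
\[
0\to L_m\to M_m\to\overline M\to0,\qquad0\to\overline M\to V\otimes M_m\to L_{m+1}\to0,
\]
which give the remaining statements. \qed

\end{document}
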